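\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,text={160mm,230mm},centering]{geometry}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\htop}{h_{\rm top}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\diam}{Diam}

\begin{document}

\title{Continuity of the spectral decomposition above the critical entropy for $C^r$ surface diffeomorphisms}
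\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a $C^r$ diffeomorphism of a closed surface, $1<r\le\infty$, and let $t>\lmin(f)/r$. We prove that every homoclinic class with entropy at least $t$ of a nearby diffeomorphism is the continuation of such a class of $f$. The number of these classes is therefore upper semicontinuous. This proves two conjectures of Buzzi, Luo and Yang and extends their theorem on measures of maximal entropy to the whole spectral decomposition above $\lmin(f)/r$. We also settle their conjecture on SRB measures and treat equilibrium states.

The threshold is optimal: at $\htop(f)=\lmin(f)/r$, a diffeomorphism with one measure of maximal entropy can be a $C^r$ limit of diffeomorphisms with infinitely many ergodic ones. This proves a conjecture of Buzzi, Crovisier and Sarig.
\end{abstract}

\tableofcontents

\section{Introduction}

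The topological entropy $\htop(f)$ of a diffeomorphism is the supremum of the entropies $h_\mu(f)$ of its ergodic invariant probability measures. A measure attaining it is a \emph{measure of maximal entropy} (MME), and $N_f$ denotes the number of ergodic MMEs. Throughout, $M$ is a closed surface and $f$ is a $C^r$ diffeomorphism of $M$, where $r>1$ is real or $r=\infty$ (with $1/\infty=0$). For a compact invariant set $\Lambda$, put
$$\lambda^u(\Lambda,f)=\lim_{n\to\infty}\frac1n\log\sup_{x\in\Lambda}\|D_xf^n\|,$$
and let $\lambda^u(f)=\lambda^u(M,f)$ and $\lmin(f)=\min\{\lambda^u(f),\lambda^u(f^{-1})\}$.

Buzzi, Crovisier and Sarig \cite{BCS22} divided the hyperbolic ergodic measures into \emph{homoclinic classes} and proved that only finitely many classes have entropy above a given $t>\lmin(f)/r$. When $\htop(f)>\lmin(f)/r$ this gives $N_f<\infty$, while $N_f\ge1$ is due to Newhouse \cite{New89} for $r=\infty$ and to Burguet \cite{Bur24} for finite $r$. Under the same condition, Buzzi, Luo and Yang \cite{BLY} showed that $N_g\le N_f$ for all $g$ close to $f$; the case $r=\infty$ is in \cite{BCS22}. Their argument needs the convergence of Lyapunov exponents, which holds when the entropy tends to $\htop(f)$. They conjectured that semicontinuity holds at every entropy level above $\lmin(f)/r$.

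Later work on perturbations concerns $C^\infty$ systems and the upper part of the entropy range. Burguet, Luo and Yang \cite{BuLY} obtain uniform hyperbolicity estimates for measures with entropy above $\htop(f)/2$. Burguet, Liao and Tong \cite{BLT} prove the semicontinuity of $N_f$ in any dimension under an entropy gap condition.

Here we treat the whole range $t>\lmin(f)/r$, for every $r>1$, and show that it cannot be enlarged.

\subsection{Main results}

The entropy of a homoclinic class $C$ is $h(f,C)=\sup_{\mu\in C}h_\mu(f)$. Let $\cH(f,t)$ be the set of classes with $h(f,C)\ge t$. Each class $C$ contains a periodic saddle orbit; we fix one. For $g$ close to $f$, the \emph{continuation} $C_g$ is the class of the hyperbolic continuation of this orbit. Two choices of orbit give the same class when $g$ is close enough to $f$.

\begin{theoremalph}\label{T:classes}
Let $f$ be a $C^r$ surface diffeomorphism and $t>\lmin(f)/r$. There are $\delta>0$ and a $C^r$ neighborhood $\cU$ of $f$ such that, for every $g\in\cU$,
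$$\cH(g,t-\delta)\subset\{C_g:\ C\in\cH(f,t)\}.$$
In particular, $\#\cH(g,t)\le\#\cH(f,t)<\infty$.
\end{theoremalph}

The inequality is the first conjecture of \cite[Section 1.2]{BLY}. The inclusion gives the second one, without its hypothesis that the two cardinalities agree. The next result says that the entropy of a class can only jump when the class merges with another one.

\begin{theoremalph}\label{T:cont}
Let $f$ and $t$ be as in Theorem~\ref{T:classes}. Each $C\in\cH(f,t)$ contains exactly one measure $m_C$ with entropy $h(f,C)$. Moreover, let $f_n\to f$ in the $C^r$ topology.
\begin{enumerate}
\item[(1)] Let $D_n$ be a class of $f_n$ such that $\cC=\{C\in\cH(f,t):C_{f_n}=D_n\}$ is nonempty and independent of $n$. Then $h(f_n,D_n)\to H:=\max_{C\in\cC}h(f,C)$. If $\mu_n\in D_n$ and $h_{\mu_n}(f_n)\to H$, every limit point of $(\mu_n)$ is a convex combination of the $m_C$ with $C\in\cC$ and $h(f,C)=H$.
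\item[(2)] If $\#\cH(f_n,t)=\#\cH(f,t)$ for all $n$, then $C\mapsto C_{f_n}$ is a bijection between these sets for large $n$, and $h(f_n,C_{f_n})\to h(f,C)$ and $m_{C_{f_n}}\to m_C$.
\end{enumerate}
\end{theoremalph}

Let $N_f^{\rm SRB}(b)$ be the number of ergodic SRB measures with entropy \emph{at least} $b$.

\begin{theoremalph}\label{T:SRB}
Let $f$ be a $C^r$ surface diffeomorphism and $b>\lambda^u(f)/r$. Then $N_g^{\rm SRB}(b)\le N_f^{\rm SRB}(b)<\infty$ for all $g$ in a $C^r$ neighborhood of $f$.
\end{theoremalph}

The third conjecture of \cite[Section 1.2]{BLY} is the case $r=\infty$, worded with ``entropy larger than $b$''. If this is read as a strict inequality, Theorem~\ref{T:SRB} proves it whenever $b$ is not the entropy of an ergodic SRB measure of $f$. At these exceptional values the strict version can fail (Remark~\ref{R:strict}).

For an ergodic measure $\nu$, let $\lambda^u(\nu,f)$ be the positive part of its largest Lyapunov exponent. For a H\"older function $\phi$, let $P(f,\phi)$ be the topological pressure and $N_f(\phi)$ the number of ergodic equilibrium states.

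\begin{theoremalph}\label{T:eq}
Let $f$ be a $C^r$ surface diffeomorphism and $\phi$ a H\"older function. Assume that $f$ or $f^{-1}$ satisfies
\begin{equation}\label{e:gap}
P(f,\phi)>\sup_{\nu\ {\rm ergodic}}\Big(\int\phi\,d\nu+\frac{\lambda^u(\nu,f)}r\Big).
\end{equation}
Then $1\le N_g(\psi)\le N_f(\phi)<\infty$ for all $g$ that are $C^r$-close to $f$ and all H\"older $\psi$ that are uniformly close to $\phi$.
\end{theoremalph}

The case $\phi=\psi=0$ is \cite[Theorem A]{BLY}. The hypothesis holds if $P(f,\phi)>\sup\phi+\lmin(f)/r$, in which case the finiteness of $N_f(\phi)$ is in \cite{BCS22}. For further properties of equilibrium states of a fixed map, see \cite{BCS25,LY26}.

The strict inequalities in Theorems~\ref{T:classes} and~\ref{T:eq} are necessary.

\begin{theoremalph}\label{T:sharp}
Let $1<r<\infty$. Every closed surface carries a $C^\infty$ diffeomorphism $f$ such that, with $t=\log2$,
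$$\htop(f)=\lmin(f)/r=t,\qquad N_f=\#\cH(f,t)=1,$$
and every $C^r$ neighborhood of $f$ contains some $g$ with $\htop(g)=t$ and $N_g=\#\cH(g,t)=\infty$.
\end{theoremalph}

Since $\lmin$ is upper semicontinuous, we get diffeomorphisms with infinitely many ergodic MMEs and $\htop(g)>\lmin(g)/r-\eps$, for any $\eps>0$. This was conjectured in \cite[Section 1.8]{BCS22}, where examples with infinitely many classes of large entropy are also announced. Remark~\ref{R:nomax} settles another conjecture from that section.

Theorems~\ref{T:classes}--\ref{T:eq} follow from one inequality, which has no entropy hypothesis.

\begin{theoremalph}\label{T:main}
Let $f_n\to f$ in the $C^r$ topology. Let $\mu_n$ be $f_n$-ergodic measures converging to a measure $\mu$ with ergodic decomposition $\mu=\int\nu\,d\tau(\nu)$. Let $\cA$ be the union of the classes $C$ of $f$ such that $\mu_n\in C_{f_n}$ for infinitely many $n$. Set $h_\cA(\nu)=h_\nu(f)$ if $\nu\in\cA$ and $h_\cA(\nu)=0$ otherwise. Then, for every $s\in[0,1]$,
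\begin{multline}\label{e:main}
\limsup_{n\to\infty}\big(h_{\mu_n}(f_n)-s\lambda^u(\mu_n,f_n)\big)\\
\le\int\max\Big\{h_\cA(\nu)-s\lambda^u(\nu,f),\ \frac{1-s}r\,\lambda^u(\nu,f)\Big\}\,d\tau(\nu).
\end{multline}
\end{theoremalph}

The closest earlier result is the main theorem of Burguet \cite{Bur24}, a finite smoothness version of \cite{BCS22b}. For each $\alpha>\lambda^u(f)/r$ it provides a splitting $\mu=\beta\mu_1+(1-\beta)\mu_0$ with $\limsup h_{\mu_n}(f_n)\le\beta h_{\mu_1}(f)+(1-\beta)\alpha$. In \eqref{e:main}, a component contributes its entropy only if it is homoclinically linked to the measures $\mu_n$, and each component contributes its own exponent instead of $\lambda^u(f)$. The parameter $s$ serves for SRB measures.

\begin{Remark}\label{R:weak}
The proof of Theorem~\ref{T:main} only uses that $f_n\to f$ in $C^1$ with bounded $C^r$ norms (for all finite orders if $r=\infty$). This property passes to the inverses.
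\end{Remark}

\subsection{Some open problems}

We do not answer the question in \cite{BLY} of whether local constancy of $N_g$ forces the ergodic MMEs to have disjoint supports. We also do not know whether $\lambda^u(f)$ can be replaced by $\lmin(f)$ in Theorem~\ref{T:SRB}. For $b>\lmin(f)/r$, Theorem~\ref{T:classes} does show that $N_g^{\rm SRB}(b)$ is locally bounded.

\subsection{Outline of the proof}

We cut the orbits of $f_n$ into long blocks of a fixed length. Most blocks follow a typical orbit of some component $\nu$ of $\mu$, with exponent $\lambda$ and entropy $h$. We count the pieces of bounded geometry into which an unstable curve must be cut during one block.
\begin{enumerate}
\item As long as the derivative of the curve grows at a rate below $\lambda/r$, pieces are created at rate $\lambda/r$, whatever their itineraries.
\item Once the derivative is larger, it grows at the full rate $\lambda$ until the end of the block. Each itinerary then needs essentially one piece, so pieces are created at rate $h$.
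\item If $h>\lambda/r$ but the class of $\nu$ does not continue to the class of $\mu_n$, then $\mu_n$ is confined by small $su$-quadrilaterals. A single itinerary remains, so $h$ can be replaced by $0$.
\end{enumerate}
The first two steps use Yomdin's method \cite{Yom87} in the form developed by Burguet \cite{Bur12,Bur24}. The distinction between the two regimes is akin to the neutral and geometric times of \cite{BCS22b,Bur24}. The geometry of the third step comes from \cite{BCS22,BLY}. What is new is an estimate for a single block, valid for each component separately, in which the set of itineraries can be restricted. No convergence of exponents is needed.

\subsection{Outline of the paper}

Section~\ref{S:NUH} lists the known results that we use. Section~\ref{S:rep} proves the estimate for one block. Sections~\ref{S:geo} and~\ref{S:count} prove Theorem~\ref{T:main}. Section~\ref{S:proofs} derives Theorems~\ref{T:classes}--\ref{T:eq} and builds the examples of Theorem~\ref{T:sharp}.

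\section{Non-uniformly hyperbolic dynamics}\label{S:NUH}

\subsection{Lyapunov exponents}

If $\mu=\int\nu\,d\tau(\nu)$ is an ergodic decomposition, the subadditive ergodic theorem gives
\begin{equation}\label{e:usc}
\int\lambda^u(\nu,f)\,d\tau(\nu)=\inf_{q\ge1}\frac1q\int\log^+\|D_xf^q\|\,d\mu(x).
\end{equation}
This quantity is thus upper semicontinuous in $(f,\mu)$. Similarly, $\lambda^u(f)=\sup_\nu\lambda^u(\nu,f)$ is upper semicontinuous in $f$.

Ruelle's inequality \cite{Rue78} reads $h_\nu(f)\le\lambda^u(\nu,f)$. Hence an ergodic measure of positive entropy is of \emph{saddle type}: it has a positive and a negative exponent. The ergodic SRB measures are those with $h_\nu(f)=\lambda^u(\nu,f)>0$ \cite{LY85,Bro22}. An ergodic measure with two positive exponents is carried by a periodic source \cite{Kat80}.

\subsection{Homoclinic classes and horseshoes}

Two ergodic measures of saddle type are \emph{homoclinically related}, written $\sim$, if the unstable manifolds of typical orbits of each meet transversely the stable manifolds of typical orbits of the other. The equivalence classes are the homoclinic classes \cite[Section 2]{BCS22}; they are the same for $f$ and $f^{-1}$. We identify a periodic orbit with its invariant measure.

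A \emph{horseshoe} is an infinite, transitive, locally maximal, totally disconnected hyperbolic set. All its ergodic measures lie in one class $C$, and we say that the horseshoe is in $C$. For $g$ close to $f$ in $C^1$, its continuation has the same entropy and is in $C_g$.

\begin{Theorem}\label{T:known}
Let $f$ be a $C^r$ surface diffeomorphism.
\begin{enumerate}
\item[(1)] There are countably many classes. Each is a Borel set of measures and contains a periodic orbit. If $\nu\sim O$, then $\nu\big(\overline{W^u(O)}\cap\overline{W^s(O)}\big)=1$.
\item[(2)] If $\nu$ is ergodic, $h_\nu(f)>0$ and $\eta>0$, the class of $\nu$ contains a horseshoe $\Lambda$ with $\htop(f|_\Lambda)>h_\nu(f)-\eta$ and $\lambda^u(\Lambda,f)<\lambda^u(\nu,f)+\eta$, all of whose invariant measures are $\eta$-close to $\nu$.
\item[(3)] A class $C$ contains at most one measure of entropy $h(f,C)>0$, at most one equilibrium state of a given H\"older potential, and at most one SRB measure.
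\end{enumerate}
\end{Theorem}

Item (1) is in \cite[Section 2]{BCS22}. Item (2) is Katok's horseshoe theorem; see \cite{Kat80,Gel16} and \cite[Section 2]{BCS22}. Item (3) comes from the coding of a class by an irreducible Markov shift \cite[Section 3, Corollary 3.3]{BCS22}; for SRB measures it goes back to \cite{RRTU}.

For finite $r$, call an ergodic measure \emph{thick} if $h_\nu(f)>\lambda^u(\nu,f)/r$, and call a horseshoe \emph{thick} if $\htop(f|_\Lambda)>\lambda^u(\Lambda,f)/r$. The class of a thick measure contains a thick horseshoe. The continuation of a thick horseshoe is thick for $g$ close to $f$ in $C^1$.

\subsection{Quadrilaterals and Sard's theorem}

An \emph{$su$-quadrilateral} for a periodic saddle orbit $O$ is an open disk $Q$, contained in a chart, bounded by four compact arcs that lie alternately in $W^s(O)$ and $W^u(O)$ and are transverse at the corners. If the four arcs are slightly extended and then $C^1$-perturbed, they bound a disk $Q'$ whose boundary is uniformly close to $\partial Q$. A given compact subset of $Q$ then lies in $Q'$, and a given point outside $\overline Q$ lies outside $\overline{Q'}$. In particular, $Q$ has a continuation $Q_g$.

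\begin{Theorem}[{\cite[Proposition 2.19]{BCS22}}]\label{T:quad}
If $\nu$ is ergodic, $h_\nu(f)>0$ and $O\sim\nu$, then $\nu$-almost every point lies in $su$-quadrilaterals for $O$ of arbitrarily small diameter.
\end{Theorem}

The sides approximate local invariant manifolds of points in a Pesin block. By the inclination lemma they can be taken in $W^s(O)$ and $W^u(O)$ for any prescribed $O\sim\nu$.

\begin{Theorem}[{\cite[Theorem 4.2 and Section 4]{BCS22}}]\label{T:sard}
Let $\Lambda$ be a thick horseshoe and $O\subset\Lambda$ a periodic orbit. Suppose that a finite union of compact $C^r$ arcs meets $W^s_\loc(z)$ for all $z$ in a nonempty relatively open subset of $\Lambda$. Then one of the arcs meets $W^s(O)$ transversely.
\end{Theorem}

Indeed, the cited theorem shows that the stable leaves tangent to a $C^r$ arc have transverse dimension at most $1/r$. The leaves through an open subset of $\Lambda$ have transverse dimension at least $\htop(f|_\Lambda)/\lambda^u(\Lambda,f)>1/r$. So some intersection is transverse, and $W^s(O)$ accumulates on the corresponding leaf in the $C^1$ topology.

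\subsection{The Ledrappier--Young formula}

The conditional measures of $\nu$ on unstable manifolds have dimension $h_\nu(f)/\lambda^u(\nu,f)$; see \cite{LY85}, and \cite{Bro22} for $r<2$. We use this in the following form.

\begin{Theorem}\label{T:dim}
Let $\nu$ be ergodic with $h_\nu(f)>0$, and let $\nu(Z)>0$. There is an embedded compact $C^r$ arc $\sigma$ in an unstable manifold such that $\sigma^{-1}(Z)$ has Hausdorff dimension at least $h_\nu(f)/\lambda^u(\nu,f)$.
\end{Theorem}

\section{Burguet's reparametrizations revisited}\label{S:rep}

In this section $r=k+\alpha$ is finite, with $k\ge1$ an integer and $0<\alpha\le1$. We embed $M$ isometrically in some $\RR^d$ and use the Euclidean distance. The constants $c,c_0,c_1$ and those implicit in $O(\cdot)$ depend only on $r$ and $d$.

\subsection{One iterate}

For a vector-valued function $u$ on a compact interval $I$, let
$$\|u\|_I=\sum_{j=0}^{k-1}|I|^j\sup_I|u^{(j)}|+|I|^{r-1}\sup_{t\ne t'}\frac{|u^{(k-1)}(t)-u^{(k-1)}(t')|}{|t-t'|^\alpha}.$$
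This norm decreases when $I$ is replaced by a subinterval. A curve $\gamma:I\to M$ is \emph{$\eps$-small} if $|I|\,\|\gamma'\|_I\le\eps$. This notion is invariant under affine changes of parameter. The next lemma is a variant of the reparametrization lemma of \cite{Bur12,Bur24}.

\begin{Lemma}\label{L:one}
There is $c_0\ge1$ such that the following hold.
\begin{enumerate}
\item[(1)] Given a $C^r$-bounded family of diffeomorphisms, there is $\eps>0$ such that, for every $G$ in the family, every $\eps$-small $\gamma:I\to M$ and every $t\in I$,
$$\|(G\circ\gamma)'\|_I\le(1+\|D_{\gamma(t)}G\|)\,\|\gamma'\|_I.$$
\item[(2)] If $\|u\|_I\le A$ and $0<B\le A$, the set $\{|u|\le B\}$ is covered by at most $c_0(A/B)^{1/(r-1)}$ intervals $J\subset I$, with disjoint interiors, such that $\|u\|_J\le c_0B$.
\item[(3)] If $\|\gamma'\|_I\le c_0B$ and $\diam V\le\eps$, the set $\{t:\gamma(t)\in V,\ |\gamma'(t)|\ge B/e\}$ is covered by at most $c$ subintervals of length at most $\eps/(c_0B)$.
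\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Assume $I=[0,1]$. Extend $G$ to a tubular neighborhood by composing with the nearest point projection; this does not change $\|D_xG\|$ for $x\in M$. Put $w=DG\circ\gamma-DG(\gamma(t))$. By the chain rule, $\|w\|_I$ is at most $\eps^\alpha$ times a constant depending on the family. Now $(G\circ\gamma)'=DG(\gamma(t))\gamma'+w\gamma'$, and Leibniz' rule gives $\|w\gamma'\|_I\le c\|w\|_I\|\gamma'\|_I\le\|\gamma'\|_I$ if $\eps$ is small.

(2) Cut $I$ into $\lceil(A/B)^{1/(r-1)}\rceil$ equal intervals $I'$. On each of them the last term of $\|u\|_{I'}$ is at most $B$. So a Taylor polynomial $p$ of degree $k-1$ satisfies $|u-p|\le B$ on $I'$ and $\|u-p\|_{I'}\le(k+1)B$. The set $\{|p|\le3B\}\cap I'$ has at most $k$ components, and the nondegenerate ones cover $\{|u|\le B\}\cap I'$. On such a component $J$ we have $\|p\|_J\le c\sup_J|p|\le3cB$, because all norms on polynomials of degree less than $k$ on $[0,1]$ are equivalent.

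(3) Cut $I$ into a bounded number of intervals on which $\gamma'$ oscillates by at most $B/2e$. If one of them contains a point with $|\gamma'|\ge B/e$, then $|\gamma(t)-\gamma(t')|\ge B|t-t'|/2e$ on it. Its intersection with $\gamma^{-1}(V)$ thus has diameter at most $2e\eps/B$.
\end{proof}

\subsection{One block}

Fix $G$ and $\eps$ as in Lemma~\ref{L:one}(1), and an integer $L$ with $1+\|DG^{\pm1}\|\le e^L$. Put
$$S_j(x)=\sum_{i=0}^{j-1}\log(1+\|D_{G^ix}G\|).$$

\begin{Definition}
Let $\lambda,h\ge0$. A set $U\subset M$ is a \emph{$(\lambda,h)$-block} for $G$, of length $N$ and error $E$, if:
\begin{enumerate}
\item[(B1)] $|S_j(x)-j\lambda|<E$ for $x\in U$ and $0\le j\le N$;
\item[(B2)] at each $x\in U$ there is an orthonormal basis $(e_1,e_2)$ of $T_xM$ such that, for $0\le j\le N$,
$$\big|\log^+|DG^je_1|-j\lambda\big|<E,\qquad|DG^je_2|<e^E;$$
\item[(B3)] for each $0\le m\le N$, the set $U$ is a union of at most $e^{(N-m)h+E}$ sets $V$ such that $\diam G^j(V)<\eps$ for $m<j\le N$.
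\end{enumerate}
\end{Definition}

These conditions are open. If a compact set is a block for $G$, then some neighborhood of it is a block, with the same parameters, for all maps $C^1$-close to $G$. For $s\in[0,1]$ we write
$$\pi_s(\lambda,h)=\max\{h-s\lambda,\ (1-s)\lambda/r\}.$$

\begin{Proposition}\label{P:block}
Let $U$ be a $(\lambda,h)$-block of length $N\ge1$ and error $E\ge L+N\log(6L^2)$. Let $\gamma:I\to M$ be $\eps$-small. Then $\gamma^{-1}(U)$ is covered by a finite family $\cJ$ of subintervals on each of which $G^N\circ\gamma$ is $\eps$-small, and such that
$$\sum_{J\in\cJ}\big(|J|/|I|\big)^s\le\exp\big(N\pi_s(\lambda,h)+c_1E\big)\qquad(0\le s\le1).$$
\end{Proposition}

\begin{proof}
Note that $E>2$ and $N\le E$, and that $\lambda\le2E$ by (B1) if $U\ne\emptyset$. Rescale so that $|I|=\eps$; then $\|\gamma'\|_I\le1$. Write $\gamma_j=G^j\circ\gamma$.

\medskip\noindent\emph{Step 1: a large vector grows at full rate.} We claim that if $x\in U$, $v\in T_xM$, $|v|\le1$ and $|DG^jv|>e^{4E}$ for some $j\le N$, then
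\begin{equation}\label{e:full}
\log|DG^Nv|\ge\log|DG^jv|+(N-j)\lambda-3E.
\end{equation}
Write $v=v_1e_1+v_2e_2$. By (B2), $|v_1||DG^je_1|\ge\frac34|DG^jv|>e^{3E}$. Hence $j\lambda>2E$, and (B2) holds at times $j$ and $N$ with $\log$ in place of $\log^+$. It follows that
$$|v_1||DG^Ne_1|\ge\tfrac34|DG^jv|\,e^{(N-j)\lambda-2E}\ge2e^E\ge2|v_2||DG^Ne_2|.$$
So $|DG^Nv|\ge\frac38|DG^jv|\,e^{(N-j)\lambda-2E}$, which gives \eqref{e:full}.

\medskip\noindent\emph{Step 2: types.} Let $t\in I$ with $x=\gamma(t)\in U$. Let $m\in\{0,\dots,N\}$ be the largest integer such that
$$|\gamma_j'(t)|\le\exp\big(4E+S_j(x)/r\big)\quad\text{for all }j\le m.$$
Define the integers
$$a_j=\lceil S_{j+1}(x)-S_j(x)\rceil\quad(0\le j<N),\qquad
b_j=\begin{cases}\lceil4E+S_j(x)/r\rceil&\text{if }0\le j\le m,\\ \lceil\log|\gamma_j'(t)|\rceil&\text{if }m<j\le N.\end{cases}$$
The \emph{type} of $t$ is $(m,(a_j),(b_j))$. We have $b_0=\lceil4E\rceil$, $1\le a_j\le L$ and $-L\le b_{j+1}-b_j\le a_j$. Moreover, $b_{j+1}\ge b_j$ for $j\le m$. There are therefore at most $(N+1)L^N(2L+1)^N\le(6L^2)^N\le e^E$ types. By (B1), and by \eqref{e:full} at time $m+1$ when $m<N$,
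\begin{equation}\label{e:type}
\begin{gathered}
b_m=m\lambda/r+O(E),\qquad\sum_{j=m}^{N-1}a_j=(N-m)\lambda+O(E),\\
b_N\ge b_m+(N-m)\lambda-O(E).
\end{gathered}
\end{equation}

\noindent\emph{Step 3: the cover for one type and one itinerary.} Fix a type and one of the sets $V$ given by (B3) for its value of $m$. Let $T$ be the set of $t\in\gamma^{-1}(V)$ of this type. We construct covers $\cJ_0,\dots,\cJ_N$ of $T$ by intervals such that
\begin{equation}\label{e:ind}
\|\gamma_j'\|_J\le c_0e^{b_j},\qquad|J|\le\eps e^{-b_j}/c_0\qquad(J\in\cJ_j).
\end{equation}
In particular, $\gamma_j$ is $\eps$-small on each $J\in\cJ_j$. To get $\cJ_0$, cut $I$ into $\lceil c_0e^{b_0}\rceil$ equal parts.

Let $J\in\cJ_j$ meet $T$. Lemma~\ref{L:one}(1) gives $\|\gamma_{j+1}'\|_J\le c_0e^{a_j+b_j}$, while $|\gamma_{j+1}'|\le e^{b_{j+1}}$ on $T$. By Lemma~\ref{L:one}(2), $J\cap T$ is covered by at most
\begin{equation}\label{e:cut}
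c\exp\Big(\frac{a_j+b_j-b_{j+1}}{r-1}\Big)
\end{equation}
subintervals with disjoint interiors that satisfy the first condition of \eqref{e:ind} at time $j+1$. We now obtain the second condition.
\begin{itemize}
\item If $j<m$, then $|b_{j+1}-b_j-a_j/r|\le2$, so \eqref{e:cut} is at most $ce^{b_{j+1}-b_j}$. Cut the subintervals along one grid of mesh $\eps e^{-b_{j+1}}/c_0$. Their interiors are disjoint, so this \emph{adds} at most $e^{b_{j+1}-b_j}+1$ intervals. Thus $J$ has at most $ce^{b_{j+1}-b_j}$ successors.
\item If $j\ge m$, then on $T$ we have $|\gamma_{j+1}'|\ge e^{b_{j+1}-1}$ and $\gamma_{j+1}\in G^{j+1}(V)$, a set of diameter less than $\eps$. Lemma~\ref{L:one}(3) gives the second condition and only multiplies \eqref{e:cut} by a constant.
\end{itemize}
Multiplying these bounds and using \eqref{e:type}, we find
$$\#\cJ_N\le c^{N+1}\exp\Big(b_m+\frac1{r-1}\Big(\sum_{j=m}^{N-1}a_j+b_m-b_N\Big)\Big)\le e^{m\lambda/r+O(E)}.$$
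Each $J\in\cJ_N$ satisfies $|J|/|I|\le e^{-b_N}\le e^{-m\lambda/r-(N-m)\lambda+O(E)}$.

\medskip\noindent\emph{Step 4: summation.} Let $\cJ$ be the union of all the families $\cJ_N$. For one type there are at most $e^{(N-m)h+E}$ sets $V$. This type therefore contributes at most
$$\exp\big(m(1-s)\lambda/r+(N-m)(h-s\lambda)+O(E)\big)\le\exp\big(N\pi_s(\lambda,h)+O(E)\big)$$
to the sum. There are at most $e^E$ types, and the proof is complete.
\end{proof}

Outside blocks we use a crude bound. By Lemma~\ref{L:one}(1), if an $\eps$-small curve is cut into $\lceil e^L\rceil$ equal parts, their images under $G$ are $\eps$-small. Iterating,
\begin{equation}\label{e:crude}
\text{$I$ is a union of at most $e^{2LN}$ intervals on which $G^N\circ\gamma$ is $\eps$-small.}
\end{equation}

\subsection{From covers to entropy}

\begin{Lemma}\label{L:entropy}
Let $g$ be a $C^r$ diffeomorphism, $\nu$ an ergodic measure with positive entropy, and $\nu(Z)>0$. Let $s\in[0,1]$, $\beta\ge0$ and $\eps>0$. Assume that for every $\eps$-small $\gamma:I\to M$ there are arbitrarily large $n$ for which $\gamma^{-1}(Z)$ has a cover by subintervals $J$ such that $g^n\circ\gamma$ is $\eps$-small on each $J$ and $\sum(|J|/|I|)^s\le e^{n\beta}$. Then $h_\nu(g)-s\lambda^u(\nu,g)\le\beta$.
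\end{Lemma}

\begin{proof}
Write $\lambda=\lambda^u(\nu,g)$. After shrinking $Z$, the convergence $\frac1n\log\|Dg^n|_{E^u}\|\to\lambda$ is uniform on $Z$. Take $\sigma$ from Theorem~\ref{T:dim}. Cutting it into finitely many arcs and keeping one, we may assume that it is $\eps$-small. It is tangent to $E^u$ at the points of $Z$. If $J$ contains a point $t\in\sigma^{-1}(Z)$, then $|J|\le\eps/|(g^n\circ\sigma)'(t)|\le e^{-n\lambda+o(n)}$. For $s'>s+\beta/\lambda$, the sum of $|J|^{s'}$ over these intervals is at most $\exp(n\beta-n(s'-s)\lambda+o(n))$, which tends to $0$. Hence $h_\nu(g)/\lambda\le\dim_H\sigma^{-1}(Z)\le s+\beta/\lambda$.
\end{proof}

\section{The main inequality: geometry}\label{S:geo}

Here $r$ is finite. The following lemma is in substance the argument of \cite[Theorem 5.2]{BCS22} and \cite[Section 5]{BLY}. Only stable laminations are required to have large transverse dimension.

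\begin{Lemma}\label{L:cross}
Let $\Lambda,\Lambda'$ be thick horseshoes of a $C^r$ diffeomorphism $g$, and let $O\subset\Lambda$ and $O'\subset\Lambda'$ be periodic orbits. Let $Q$ be an $su$-quadrilateral for $O$, and let $p,p'\in O'$. If $W^u(p)$ and $W^s(p')$ both meet $Q$ and $M\setminus\overline Q$, then $O\sim O'$.
\end{Lemma}

\begin{proof}
We may assume $O\ne O'$. Take an arc $\gamma\subset W^u(p)$ from $Q$ to $M\setminus\overline Q$. It is disjoint from $W^u(O)$. Fix $o\in O$ and integers $k_1,k_2$ such that $g^{k_i}$ maps the $i$-th stable side of $Q$ into the interior of $W^s_\loc(o)$. For $z\in\Lambda$ near $o$, arcs of $g^{-k_1}W^s_\loc(z)$, $g^{-k_2}W^s_\loc(z)$ and $W^u(O)$ bound a disk close to $Q$. Its boundary separates the endpoints of $\gamma$. So $g^{k_1}\gamma\cup g^{k_2}\gamma$ meets $W^s_\loc(z)$. By Theorem~\ref{T:sard}, $W^u(O')$ meets $W^s(O)$ transversely.

Now take an arc $\gamma'\subset W^s(p')$ from $Q$ to $M\setminus\overline Q$, and $k$ such that $g^k\gamma'$ lies in the interior of $W^s_\loc(p')$. For $z\in\Lambda'$ near $p'$, the arc $g^{-k}W^s_\loc(z)$ meets both $Q$ and $M\setminus\overline Q$, hence $\partial Q$. If one of these arcs meets a stable side, then $z\in W^s(O)$. In that case $O\subset\Lambda'$ and so $O\sim O'$. Otherwise they all meet the unstable sides. Theorem~\ref{T:sard}, applied to $\Lambda'$ and the images of these two sides under $g^k$, shows that $W^u(O)$ meets $W^s(O')$ transversely.
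\end{proof}

For each thick ergodic measure $\nu$ of a diffeomorphism $g$, choose a thick horseshoe in its class and a periodic orbit $O'$ in this horseshoe. The \emph{cells} of $\nu$ are the sets
$$\overline{W^u(p)}\cap\overline{W^s(p')},\qquad p,p'\in O'.$$
They are finite in number and are permuted by $g$. By Theorem~\ref{T:known}(1), their union has full $\nu$-measure.

\begin{Proposition}\label{P:cells}
Let $C$ be a class of $f$ that contains a thick measure. There is a Borel set $Y_C$, of full measure for all thick measures in $C$, with the following property. Given $x\in Y_C$ and $\rho>0$, there are a neighborhood $V$ of $x$ and a $C^1$ neighborhood $\cU$ of $f$ such that, if $g\in\cU$ is $C^r$ and $\nu\notin C_g$ is a thick ergodic measure of $g$, then every cell of $\nu$ that meets $V$ has diameter less than $\rho$.
\end{Proposition}

\begin{proof}
Fix a thick horseshoe $\Lambda$ in $C$ and a periodic orbit $O\subset\Lambda$. Let $Y_C$ be the $G_\delta$ set of points lying in arbitrarily small $su$-quadrilaterals for $O$. It has the required measure by Theorem~\ref{T:quad}. Take such a quadrilateral $Q\ni x$ with diameter less than $\rho$, and a neighborhood $V$ of $x$ with $\overline V\subset Q$. For $g$ near $f$, the horseshoe $\Lambda_g$ is thick and is in $C_g$, we have $V\subset Q_g$, and $\diam Q_g<\rho$. If a cell of $\nu$ met both $V$ and $M\setminus\overline{Q_g}$, Lemma~\ref{L:cross} would give $\nu\in C_g$.
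\end{proof}

\section{The main inequality: counting}\label{S:count}

We prove Theorem~\ref{T:main}. The set $\cA$ does not depend on $r$. So the case $r=\infty$ follows from the finite case by dominated convergence, and we assume $r<\infty$.

\subsection{Reductions}

Pass to a subsequence along which the $\limsup$ is a limit, keeping the same set $\cA$. If $\mu_n$ is not thick, then
$$h_{\mu_n}(f_n)-s\lambda^u(\mu_n,f_n)\le(1-s)\lambda^u(\mu_n,f_n)/r.$$
If this happens infinitely often, \eqref{e:main} follows from \eqref{e:usc}. We therefore assume that every $\mu_n$ is thick.

A periodic source of $f$ has a neighborhood contained, for large $n$, in the basin of a periodic source of $f_n$. This neighborhood is null for $\mu_n$, hence for $\mu$. As there are countably many sources, the smallest exponent is nonpositive $\mu$-almost everywhere.

Let $\nu_x$ be the ergodic component of $\mu$ at $x$, and write
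$$\lambda(x)=\lambda^u(\nu_x,f),\qquad h(x)=h_{\nu_x}(f),\qquad\pi(x)=\pi_s(\lambda(x),h_\cA(\nu_x))\ge0.$$
The right-hand side of \eqref{e:main} is $\int\pi\,d\mu$. Let $\cB$ be the set of thick ergodic measures of $f$ outside $\cA$. Since $\pi_s(\lambda,h)=\pi_s(\lambda,0)$ when $h\le\lambda/r$, we have
\begin{equation}\label{e:pi}
\pi(x)=\pi_s(\lambda(x),0)\ \text{ if }\nu_x\in\cB,\qquad\pi(x)=\pi_s(\lambda(x),h(x))\ \text{ otherwise.}
\end{equation}

\subsection{Choice of the constants}

Fix an integer $R$ with $1+\|Dg^{\pm1}\|\le e^R$ for $g=f$ and all $g=f_n$. Fix $\eta\in(0,1)$.

The functions $\frac1q\log(1+\|D_xf^q\|)$ converge to $\lambda(x)$ in $L^1(\mu)$. So do their conditional expectations on the $f^q$-invariant sets, because $\lambda$ is invariant. We can thus choose $q$ such that, with $F=f^q$ and $L=qR$, we have $\log(6L^2)\le\eta q$, and the sums $S_j$ of $F$ satisfy
$$\Big|\lim_{j\to\infty}S_j(x)/j-q\lambda(x)\Big|<\eta q$$
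outside a set of $\mu$-measure less than $\eta$.

Let $\eps$ be given by Lemma~\ref{L:one}(1) for the family consisting of $F$ and the $f_n^q$. Let $\cP$ be a finite Borel partition into sets of diameter less than $\eps$, and put $\cP_j=\bigvee_{i=0}^{j-1}F^i\cP$.

For every large $N$ there is a Borel set $X$ with $\mu(X)>1-2\eta$ such that, for $x\in X$ and $0\le j\le N$:
\begin{enumerate}
\item[(a)] $|S_j(x)-jq\lambda(x)|<2\eta qN$;
\item[(b)] $\big|\log^+|DF^je_1|-jq\lambda(x)\big|<\eta qN$ and $|DF^je_2|<e^{\eta qN}$, for an orthonormal basis $(e_1,e_2)$ depending only on $x$;
\item[(c)] $\mu(\cP_j(F^Nx))\ge\exp(-jqh(x)-\eta qN)$;
\item[(d)] if $\nu_x\in\cB$, then $x\in Y_C$, where $C$ is the class of $\nu_x$.
\end{enumerate}
Indeed, if $u_j/j\to u$, then $\max_{j\le N}|u_j-ju|=o(N)$. With this remark, (a) follows from Birkhoff's theorem, and (b) from Oseledets' theorem, taking for $e_2$ a vector with nonpositive exponent. For (c), the Shannon--McMillan--Breiman theorem for $F^{-1}$ shows that $-\frac1j\log\mu(\cP_j(y))$ converges almost everywhere to a limit at most $qh(y)$. We apply this at $y=F^Nx$, using the invariance of $\mu$ and of $h$. Property (d) holds almost everywhere because there are countably many classes.

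Let $\ell_0=2(R/\eta+2)^2$. Fix such an $N$ with $\eta N\ge R$ and $\log(\ell_0+1)\le\eta qN$. Put $E=3\eta qN$, so that $E\ge L+N\log(6L^2)$. All blocks below have length $N$ and error $E$.

\subsection{Choice of the blocks}

Split $X$ according to the values of $\eta\lceil\lambda(x)/\eta\rceil$ and $\eta\lceil h(x)/\eta\rceil$, and according to whether $\nu_x\in\cB$. In the resulting parts choose compact sets $K_1,\dots,K_\ell$, with $\ell\le\ell_0$, of total measure greater than $1-3\eta$. Let $\lambda_i,h_i$ be the two rounded values on $K_i$.

Each $K_i$ is a $(q\lambda_i,qh_i)$-block for $F$. Conditions (B1) and (B2) follow from (a) and (b). By (c), at most $e^{(N-m)qh_i+E}$ atoms of $\cP_{N-m}$ meet $F^N(K_i)$, and their preimages under $F^N$ give (B3). By openness, there are pairwise disjoint open sets $U_i\supset K_i$ that are $(q\lambda_i,qh_i)$-blocks for $f_n^q$ for all large $n$.

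Choose $\rho>0$ such that any set of diameter less than $\rho$ keeps a diameter less than $\eps$ under the first $qN$ iterates of every $f_n$. Suppose that $\nu_x\in\cB$ on $K_i$. Cover $K_i$ by finitely many of the neighborhoods $V$ of Proposition~\ref{P:cells}, and shrink $U_i$ into their union. The finitely many classes $C$ involved are outside $\cA$, so $\mu_n\notin C_{f_n}$ for large $n$. Every cell $\Delta$ of $\mu_n$ that meets $U_i$ then has diameter less than $\rho$. Hence $U_i\cap\Delta$ satisfies (B3) with a single set. Put $h_i'=0$ for these indices $i$, and $h_i'=h_i$ for the others. For large $n$ we have shown:
\begin{equation}\label{e:blocks}
\text{for every cell $\Delta$ of $\mu_n$, the set $U_i\cap\Delta$ is a $(q\lambda_i,qh_i')$-block for $f_n^q$.}
\end{equation}

Let $U_0=M\setminus(U_1\cup\dots\cup U_\ell)$. Define $\Phi=\pi_s(\lambda_i,h_i')$ on $U_i$ for $i\ge1$, and $\Phi=2R$ on $U_0$. Then $0\le\Phi\le2R$, so $\Phi$ is upper semicontinuous. By \eqref{e:pi}, $\Phi\le\pi+\eta$ on each $K_i$. Hence $\int\Phi\,d\mu\le\int\pi\,d\mu+\eta+6R\eta$, and for large $n$,
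\begin{equation}\label{e:Phi}
\int\Phi\,d\mu_n\le\int\pi\,d\mu+8R\eta.
\end{equation}

\subsection{Bounding the entropy of $\mu_n$}

Fix a large $n$ and let $H=f_n^{qN}$. The Birkhoff limit of $\Phi$ under $H$ is at most $\int\Phi\,d\mu_n$ on a set of positive $\mu_n$-measure. So there are a cell $\Delta$ of $\mu_n$ and a set $Z\subset\Delta$ with $\mu_n(Z)>0$ such that, for all large $k$ and all $x\in Z$,
\begin{equation}\label{e:birk}
\sum_{j=0}^{k-1}\Phi(H^jx)\le k\Big(\int\Phi\,d\mu_n+\eta\Big).
\end{equation}

Let $\gamma:I\to M$ be $\eps$-small. Consider the points $x\in Z$ with a given itinerary $(i_0,\dots,i_{k-1})$, meaning that $H^jx\in U_{i_j}$. Then $H^jx\in U_{i_j}\cap H^j\Delta$, and $H^j\Delta$ is a cell. For $j=0,\dots,k-1$ in turn, we subdivide each interval obtained so far. We use Proposition~\ref{P:block} and \eqref{e:blocks} if $i_j\ne0$, and \eqref{e:crude} if $i_j=0$. Step $j$ multiplies the sum of the $s$-th powers of the lengths by at most $\exp(qN\,\Phi|_{U_{i_j}}+c_1E)$.

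There are at most $(\ell+1)^k\le e^{\eta qNk}$ itineraries. By \eqref{e:birk}, we obtain a cover of $\gamma^{-1}(Z)$ by intervals $J$ on which $H^k\circ\gamma$ is $\eps$-small, with
$$\sum_J\big(|J|/|I|\big)^s\le\exp\Big(kqN\Big(\int\Phi\,d\mu_n+(2+3c_1)\eta\Big)\Big).$$
Lemma~\ref{L:entropy} and \eqref{e:Phi} now give
$$h_{\mu_n}(f_n)-s\lambda^u(\mu_n,f_n)\le\int\pi\,d\mu+(8R+2+3c_1)\eta$$
for all large $n$. Since $R$ and $c_1$ do not depend on $\eta$, Theorem~\ref{T:main} is proved.\qed

\section{Proof of the main theorems and constructions}\label{S:proofs}

In the proofs of Theorems~\ref{T:classes} and~\ref{T:cont} we assume $\lmin(f)=\lambda^u(f)$. This is allowed by Remark~\ref{R:weak}, since inversion preserves classes and entropies. Whenever we apply Theorem~\ref{T:main}, we first pass to a subsequence along which $\mu_n$ converges. For $s=0$ the theorem reads
\begin{equation}\label{e:s0}
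\limsup_{n\to\infty}h_{\mu_n}(f_n)\le\int\max\{h_\cA(\nu),\ \lambda^u(\nu,f)/r\}\,d\tau(\nu).
\end{equation}

\subsection{Proof of Theorem~\ref{T:classes}}

Let $f_n\to f$, and let $\mu_n$ be $f_n$-ergodic with $\liminf h_{\mu_n}(f_n)\ge t$. The integrand in \eqref{e:s0} is at least $t$ for some $\nu$. As $\lambda^u(\nu,f)/r<t$, this measure lies in $\cA$ and has entropy at least $t$. Thus
\begin{equation}\label{e:capture}
\text{some $C\in\cH(f,t)$ satisfies $\mu_n\in C_{f_n}$ for infinitely many $n$.}
\end{equation}
If $\cH(f,t)$ were infinite, we could take $f_n=f$ and $\mu_n$ in pairwise distinct classes, contradicting \eqref{e:capture}. So the continuations of all classes in $\cH(f,t)$ are defined on a common neighborhood of $f$. If the inclusion of Theorem~\ref{T:classes} failed, there would be $f_n\to f$ and classes $D_n\in\cH(f_n,t-1/n)$ different from all these continuations. Measures $\mu_n\in D_n$ with entropy greater than $t-2/n$ would again contradict \eqref{e:capture}.\qed

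\subsection{Proof of Theorem~\ref{T:cont}}

Consider the situation of item (1). Theorem~\ref{T:known}(2) and the persistence of horseshoes give $\liminf h(f_n,D_n)\ge H$. Let $\mu_n\in D_n$ satisfy $\liminf h_{\mu_n}(f_n)\ge H$. A class contained in $\cA$ either belongs to $\cC$ or has entropy less than $t\le H$. So the integrand in \eqref{e:s0} is at most $H$. Therefore $h_{\mu_n}(f_n)\to H$, and the integrand equals $H$ almost everywhere. In other words, $\tau$-almost every $\nu$ has entropy $H$ and lies in a class of $\cC$.

Taking $f_n=f$ and $D_n=C$ proves the existence of $m_C$. It is unique by Theorem~\ref{T:known}(3). Item (1) follows, since the entropy of $\mu_n$ may be chosen within $1/n$ of $h(f_n,D_n)$.

In item (2), Theorem~\ref{T:classes} and the equality of cardinalities force $C\mapsto C_{f_n}$ to be a bijection for large $n$. The measures $m_{C_{f_n}}$ exist because $t>\lmin(f_n)/r$ for large $n$. It remains to apply item (1) with $\cC=\{C\}$.\qed

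\subsection{Proof of Theorem~\ref{T:SRB}}

Let $f_n\to f$, and let $\mu_n$ be ergodic SRB measures of $f_n$ with entropy at least $b$. Write $\lambda(\nu)=\lambda^u(\nu,f)$. For $s<1$, the left-hand side of \eqref{e:main} is at least $(1-s)b$. Dividing by $1-s$, we get
$$b\le\int\max\Big\{\lambda(\nu)-\frac{\lambda(\nu)-h_\cA(\nu)}{1-s},\ \frac{\lambda(\nu)}r\Big\}\,d\tau(\nu).$$
As $s\to1$, the integrand converges boundedly. Its limit is $\lambda(\nu)=h_\nu(f)$ if $\nu$ is an SRB measure in $\cA$, and $\lambda(\nu)/r<b$ otherwise. Hence $f$ has an ergodic SRB measure of entropy at least $b$ whose class $C$ satisfies $\mu_n\in C_{f_n}$ for infinitely many $n$.

Distinct ergodic SRB measures lie in distinct classes, so $N_f^{\rm SRB}(b)\le\#\cH(f,b)<\infty$. If $N_{f_n}^{\rm SRB}(b)>N_f^{\rm SRB}(b)$ along a sequence $f_n\to f$, we could choose $\mu_n$ outside the continuations of these $N_f^{\rm SRB}(b)$ classes. This contradicts the previous paragraph.\qed

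\begin{Remark}\label{R:strict}
The number of ergodic SRB measures with entropy strictly greater than $b$ need not be upper semicontinuous. Take a smooth path $(f_a)_{0\le a\le1}$ of Anosov diffeomorphisms of the torus such that $f_1$ is linear and $f_0$ has two periodic orbits with different unstable exponents. The entropy $e(a)$ of the unique SRB measure is continuous. The SRB measure of $f_0$ is not its MME, so $0<e(0)<e(1)$; see \cite{Bow75}. Let $b=e(0)$ and $a_*=\max\{a:e(a)\le b\}<1$. The number in question is $0$ for $f_{a_*}$ and $1$ for every $f_a$ with $a>a_*$.
\end{Remark}

\subsection{Proof of Theorem~\ref{T:eq}}

We may assume that $f$ satisfies \eqref{e:gap}. Let $f_n\to f$ in $C^r$ and $\phi_n\to\phi$ uniformly. Let $\mu_n$ be $f_n$-ergodic with $\liminf\big(h_{\mu_n}(f_n)+\int\phi_n\,d\mu_n\big)\ge P(f,\phi)$. By \eqref{e:s0},
$$P(f,\phi)\le\int\max\Big\{h_\cA(\nu)+\int\phi\,d\nu,\ \frac{\lambda^u(\nu,f)}r+\int\phi\,d\nu\Big\}\,d\tau(\nu).$$
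The first term in the maximum is at most $P(f,\phi)$, and the second is strictly smaller. So $\tau$-almost every $\nu$ is an equilibrium state belonging to $\cA$.

Now take $f_n=f$ and $\phi_n=\phi$. We see that an ergodic equilibrium state exists. By \eqref{e:gap}, all of them have positive entropy, and by Theorem~\ref{T:known}(3) they lie in distinct classes. An infinite sequence of them would have $\cA=\emptyset$, so $N_f(\phi)<\infty$.

Applying Theorem~\ref{T:known}(2) to an equilibrium state shows that the pressure is lower semicontinuous at $(f,\phi)$. The right-hand side of \eqref{e:gap} is upper semicontinuous by \eqref{e:usc}. Thus \eqref{e:gap} holds for $(g,\psi)$ near $(f,\phi)$, and $N_g(\psi)\ge1$. Finally, suppose that $N_{f_n}(\phi_n)>N_f(\phi)$ along a sequence. Then some ergodic equilibrium states $\mu_n$ of $(f_n,\phi_n)$ avoid the continuations of the classes of the equilibrium states of $(f,\phi)$. This contradicts the first paragraph.\qed

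\subsection{Construction of examples}

Creating entropy by small oscillations along a homoclinic loop is classical \cite{Mis73,Buz14}, and we follow \cite{Buz14} in bounding entropy by Lyapunov exponents. Here we place the oscillations in infinitely many disjoint trapping regions, whose entropies can be adjusted independently.

Fix $1<r<\infty$, and put $\theta=1-1/r$ and $\kappa=3/\theta$. Given $\lambda>0$ and $T\ge2$, consider the vector field
$$\dot u=\lambda u,\qquad\dot v=-\kappa\lambda v\qquad\text{on }[-1,1]^2.$$
Attach a flow box carrying $(1,y)$ to $(y,1)$ in time $T$, for $|y|<1/2$. This gives a vector field on a planar neighborhood of a homoclinic loop. Multiply it by a nonnegative cutoff function equal to $1$ near the loop. We obtain a $C^\infty$ flow $\varphi^t$ supported in a disk of $M$. It has no periodic orbits, and all its singularities except the saddle have zero linear part. Hence
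$$\htop(\varphi^1)=0,\qquad\lambda^u(\varphi^1)=\lambda,\qquad\lambda^u(\varphi^{-1})=\kappa\lambda.$$

\begin{Proposition}\label{P:ex}
For $0<t<\lambda/r$, there are diffeomorphisms $g$ arbitrarily $C^r$-close to $\varphi^1$, supported in the same disk, with $\htop(g)=t$ and $N_g=\infty$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the return map.} Fix a small $y_0>0$ and use the coordinates $(x,y)\mapsto\varphi^x(1,y)$ on $B=[0,1)\times(-y_0,y_0)$. Let $\chi\ge0$ be smooth, supported in $(-y_0,y_0)$, and equal to $1$ on $[-y_0/2,y_0/2]$. For a $C^r$-small function $\psi\ge0$ supported in $(0,1)$, define
$$g=\varphi^1\circ\Pi,\qquad\Pi(x,y)=(x,\,y+\chi(y)\psi(x))\ \text{ on }B,\qquad\Pi={\rm id}\ \text{ elsewhere}.$$
A point of $B$ returns to $B$ if and only if $z=y+\chi(y)\psi(x)$ is positive. Its first return is then
\begin{equation}\label{e:return}
\mathcal R(x,y)=\big(x-T-\sigma\bmod1,\ z^\kappa\big),\qquad\text{where }\sigma=\lambda^{-1}\log(1/z).
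\end{equation}
The return time differs from $T+\sigma$ by less than $1$, so it is at least $\sigma$. As $y_0$ is small, $z^\kappa\le z/3$. Hence recurrent points satisfy $0<y\le\sup\psi$ and $z=y+\psi(x)$. On these points, $\sigma$ is uniformly large when $\psi$ is small.

We have $d\log z=(y/z)\,d\log y+(\psi'/z)\,dx$ with $y/z\le1$. So in the coordinates $(x,\log y)$,
\begin{equation}\label{e:DR}
\log\|D\mathcal R\|\le c+\log^+\big(|\psi'(x)|/z\big),
\end{equation}
where $c$ depends only on $\lambda$ and $\kappa$. An ergodic measure $\mu$ with $\mu(B)=0$ is $\varphi^1$-invariant and has zero entropy. If $\mu(B)>0$, recurrence allows us to compute exponents in these coordinates, and Ruelle's inequality gives
\begin{equation}\label{e:ruelle}
h_\mu(g)\le\int_B\log^+\|D\mathcal R\|\,d\mu\Big/\int_B\sigma\,d\mu.
\end{equation}

\medskip\noindent\emph{Step 2: the perturbation.} Choose $t_1,t_2$ and an integer $m\ge2$ with
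$$t<t_1<t_2<\lambda/r,\qquad t_0:=\frac{t_2}{1+\theta/\kappa}+\frac{2\lambda}m<t.$$
Take pairwise disjoint intervals $I_i=[x_i-4\ell_i,x_i+4\ell_i]\subset(1/4,3/4)$ for $i\ge1$, and let $J_i=[x_i-3\ell_i,x_i+3\ell_i]$. Take smooth functions $\beta_i,\omega_i$ with values in $[0,1]$, where $\beta_i$ is supported in $I_i$ and equals $1$ on $J_i$, and $\omega_i$ is supported in $J_i$ and equals $1$ on $[x_i-\ell_i,x_i+\ell_i]$. For $a\in[0,1]$ and an integer $n_i$, set
\begin{align*}
F_{i,a}(x)&=x_i+2a\ell_i\,\omega_i(x)\sin(e^{t_1n_i}x),\\
\psi_{i,a}(x)&=\beta_i(x)^m\exp\big(\lambda(T-n_i+F_{i,a}(x)-x)\big).
\end{align*}
We choose the $n_i$ successively, each so large that the estimates below hold for all $a$, and so that $\theta n_i/\kappa>n_{i-1}$. Constants $c_i$ depend on $i$ but not on $n_i$ or $a$.

We have $\|\psi_{i,a}\|_{C^r}\le c_ie^{(rt_1-\lambda)n_i}$ and $rt_1<\lambda$. So $\psi=\sum_i\psi_{i,a_i}$ is as $C^r$-small as we wish, for all choices of the $a_i$. In particular, we may assume that $c\le\lambda\sigma/m$ on recurrent points.

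Let $Z_i=J_i\times(0,e^{-2\lambda n_i}]$. On $Z_i$ we have $z=\psi(x)(1+o(1))$ as $n_i\to\infty$. By \eqref{e:return},
\begin{equation}\label{e:trap}
\mathcal R(x,y)=\big(F_{i,a_i}(x)+o(1),\ O(e^{-\kappa\lambda n_i})\big)\quad\text{on }Z_i,
\end{equation}
and the return time is exactly $n_i$. Since $\kappa>2$, the map $\mathcal R$ sends $Z_i$ into its interior.

\medskip\noindent\emph{Step 3: entropy outside the traps.} We claim that $h_\mu(g)\le t_0$ if $\mu$ is ergodic and $\mu(Z_i)=0$ for all $i$. Consider a recurrent point $(x,y)\in B$.
\begin{itemize}
\item If $x\in I_i\setminus J_i$, then $|\psi'|\le c_ie^{-\lambda n_i}\beta_i^{m-1}\le\psi^{1-1/m}$. Outside all the $I_i$ we have $\psi'=0$. In both cases, $|\psi'|/z\le e^{\lambda\sigma/m}$.
\item If $x\in J_i$, then $\sigma\le n_i$ and $|\psi'|\le e^{(t_2-\lambda)n_i}$. So $|\psi'|/z\le e^{(t_2-\lambda)n_i+\lambda\sigma}$. This is at most $e^{t_2\sigma}$, and it is at most $1$ if $\sigma\le\theta n_i$.
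\end{itemize}
Let $W$ be the set of recurrent points with $x\in J_i$ and $\sigma>\theta n_i$ for some $i$. By \eqref{e:DR},
$$\log^+\|D\mathcal R\|\le2\lambda\sigma/m+t_2\,\sigma\,\mathbf 1_W.$$
A point of $W\setminus Z_i$ with $x\in J_i$ satisfies $e^{-2\lambda n_i}<y<e^{-\lambda\theta n_i}$. At its preimage under $\mathcal R$, the value of $z$ is $y^{1/\kappa}$. The value $\sigma_-$ of $\sigma$ there thus satisfies
$$n_{i-1}<\theta n_i/\kappa<\sigma_-<2n_i/\kappa<\theta n_i.$$
On $W$, the function $\sigma$ takes values in the intervals $(\theta n_j,n_j]$. So the preimage is not in $W$. Also $\sigma_->(\theta/\kappa)\sigma$. By invariance, $\int_B\sigma\,d\mu\ge(1+\theta/\kappa)\int_W\sigma\,d\mu$. The claim follows from \eqref{e:ruelle}.

\medskip\noindent\emph{Step 4: entropy in the traps.} Let $g_{i,a}$ be the $C^\infty$ diffeomorphism defined by the single function $\psi=\psi_{i,a}$. Step 3 applies to it, with the single trap $Z_i$. For $a=0$ we have $|\psi'|\le\lambda\psi$ on $J_i$, so $\|D\mathcal R\|$ is bounded on $Z_i$ independently of $n_i$. Hence $\htop(g_{i,0})\le t_0$ when $n_i$ is large.

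For $a=1$, the interval $[x_i-\ell_i,x_i+\ell_i]$ contains at least $e^{t_1n_i}/c_i$ disjoint closed intervals that $F_{i,1}$ maps onto $[x_i-2\ell_i,x_i+2\ell_i]$. Consider the parts of $Z_i$ above them. By \eqref{e:trap}, if a curve crosses one of these parts from left to right, its image under $\mathcal R$ crosses all of them. So all finite itineraries occur, and $\htop(g_{i,1})\ge t_1-(\log c_i)/n_i>t$.

Topological entropy is continuous on $C^\infty$ surface diffeomorphisms \cite{Kat80,New89}. We can therefore choose $a_i$ with $\htop(g_{i,a_i})=t$. By \cite{New89}, $g_{i,a_i}$ has an ergodic MME $\mu_i$. By Step 3, $\mu_i(Z_i)>0$.

Finally, let $g$ be defined by $\psi=\sum_i\psi_{i,a_i}$. An ergodic measure that charges $Z_i$ is carried by the forward orbit of $Z_i$. This orbit meets $B$ only in $Z_i$, so $g=g_{i,a_i}$ on it. With Step 3, this shows that $\htop(g)=t$ and that the $\mu_i$ are distinct ergodic MMEs of $g$.
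\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
Take two disjoint disks in $M$. In the first, put Smale's affine horseshoe with two branches and expansion factor in $(2,2^r)$. Extend it to the identity near the boundary in the usual way, so that the other recurrent points are a sink and fixed points with identity derivative. In the second disk, put $\varphi^1$ with $\lambda=r\log2$ and $T=3$. Let $f$ be the identity elsewhere.

Then $\lambda^u(f)=\lambda<\lambda^u(f^{-1})$ and $\htop(f)=\log2=\lmin(f)/r$. All ergodic measures of positive entropy lie on the horseshoe, so $N_f=\#\cH(f,\log2)=1$.

For small $\eps>0$, the flow $\varphi^{(1+\eps)t}$ is of the type described above, with exponent $(1+\eps)\lambda>r\log2$. Its time-one map is $C^\infty$-close to $\varphi^1$. Applying Proposition~\ref{P:ex} to it in the second disk gives $g$ with $\htop(g)=\log2$ and $N_g=\infty$. These MMEs lie in distinct classes by Theorem~\ref{T:known}(3).
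\end{proof}

\begin{Remark}\label{R:nomax}
In Step 4 we may instead choose $\htop(g_{i,a_i})\in(t_0,t)$ tending to $t$. Then $\htop(g)=t$. A topological homoclinic class that charges $Z_i$ contains a related periodic orbit in the interior of $Z_i$. The class lies in the closure of the unstable manifold of this orbit, hence in the closed forward orbit of $Z_i$. So every topological homoclinic class has entropy less than $\htop(g)$. As $t$ can be taken close to $\lambda/r$, the ratio $r\,\htop(g)/\lmin(g)$ can be arbitrarily close to $1$. This proves the last conjecture of \cite[Section 1.8]{BCS22}.
\end{Remark}

\end{document}
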